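# Kerr-Newman ringdown from the Teukolsky equation: an exact reduction and its consequences for charge constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ringdown constraints on black hole charge rest on numerical tables or fits of the Kerr-Newman quasinormal spectrum, and are limited by a degeneracy between charge and spin. We derive the charge dependence of the spectrum analytically. Starting from Hintz's separated equations, we show that, for every subextremal black hole, the radial and angular mode conditions are preserved by a flow along which the squared charge-to-mass ratio $\bar q^2$ is a fifth Painlevé transcendent. In an explicit domain, following the flow to zero charge turns the coupled gravito-electromagnetic problem exactly into the Teukolsky problem with rescaled parameters. This gives a template with no fitted coefficients, which we write out through order $\bar q^6$ for arbitrary modes and spins. At leading order, each gravitational frequency shift is one third of the test-field (Dudley-Finley) shift, plus a rescaling of the spin common to all modes. Graviton-photon mixing therefore reduces the ringdown Fisher information on $\bar q^2$ by exactly a factor of nine. As a separate and approximate application, published intervals for GW250114 give $\bar q\lesssim0.25$ in the null test for which GW150914 gave $\bar q<0.33$.

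## I. Introduction

A Kerr-Newman (KN) black hole (BH) is specified by its mass $M$, dimensionless spin $\chi$ and charge-to-mass ratio $\bar q$. Astrophysical BHs should be almost neutral, but the same solution describes BHs carrying magnetic or dark charge [1]. It is also one of the few departures from Kerr whose gravitational-wave (GW) emission follows from a well-posed theory.

Carullo et al. [2] built a KN ringdown template from numerical quasinormal mode (QNM) frequencies. They fitted the frequencies and damping rates of three modes with rational functions of 30 coefficients each, with residuals of 0.2–1%. They found that charge and spin are too strongly correlated for current ringdown data to separate them. With mass and spin restricted by the full signal, they obtained $\bar q<0.33$ for GW150914. Later analyses and forecasts [3,4] also treat the degeneracy numerically.

Hintz recently separated the KN perturbation equations [5]. The resulting ordinary differential equations have been solved by continued fractions [6,7] and put in a form regular at zero charge [8]. Their second-order form has an additional, apparent singularity, so they are not Teukolsky equations. Analytical control of the frequencies has remained limited to special regimes, such as slow rotation, large multipoles or near-extremality. At generic spin, the known weak-charge result is the $O(\bar q^2)$ shift of Mark et al. [9], a ratio of integrals evaluated numerically for each mode.

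In this work, we obtain the following results.

1. The charge dependence of the radial and angular eigenvalues is governed by a Painlevé V flow, at every subextremal spin and charge (Theorem 1).
2. In an explicit domain, the KN mode problem is equivalent to the Teukolsky problem, to all orders in the charge (Theorem 2). We give the equivalence explicitly through $O(\bar q^6)$ (Corollary 1).
3. The leading frequency shift obeys a one-third law (Corollary 2), which fixes how much information on the charge is lost to mixing (Theorem 3).

Our method is isomonodromic deformation. The Painlevé V linear problem is due to Jimbo and Miwa [10], and Carneiro da Cunha and collaborators have used it to solve the Teukolsky equation [11]. Batic, Schmid and Winklmeier [12] used a similar deformation to derive a first-order equation for the angular eigenvalues of the Dirac field. To our knowledge, the identification of $\bar q^2$ with the Painlevé variable and the three results above are new.

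Sec. II casts the separated equations in a common form, and Sec. III derives the reduction. Sec. IV discusses the template and current data, Sec. V treats measurability, and Sec. VI concludes. The Appendix contains analytical checks. We set $G=c=M=1$ and write

$$\varepsilon=\bar q^2,\qquad \sigma=\sqrt{1-\chi^2-\varepsilon}>0,\qquad P=(2-\varepsilon)\omega-\chi m .$$

Modes behave as $e^{-i\omega t+im\phi}$, with $\omega\neq0$.

## II. The separated QNM problem

Chandrasekhar reduced the KN perturbations to a coupled system in $(r,\theta)$ [13], which was solved numerically in Ref. [14]. As in Refs. [6,7], we define the QNMs through Hintz's separation of this system, which is exact for complex $\omega$ [5].

*Equations –* Let $\Delta=r^2-2r+\chi^2+\varepsilon$ and $K=(r^2+\chi^2)\omega-\chi m$. For the positive-spin system, the radial equations are

$$w'=(R_1+i\lambda)w_\sharp,\qquad \Delta w_\sharp'-\Big(\Delta'+2iK+\frac{4i\varepsilon\omega}{1-\varepsilon}\Delta\Big)w_\sharp=(R_1-i\lambda)w. \tag{1}$$

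The angular equations, in the basis of Refs. [6–8], are

$$i(\partial_\theta+\Theta_0)f_2=(\lambda-\Theta_1)f_1,\qquad i(\partial_\theta-\Theta_0)f_1=(\lambda+\Theta_1)f_2. \tag{2}$$

Here $\lambda$ is the separation constant and

$$R_1=\frac{3i}{2\bar q}-\frac{2\bar q\omega(r-\varepsilon)}{1-\varepsilon},\qquad \Theta_1=-\frac{3}{2\bar q}-\frac{2\bar q\chi\omega\cos\theta}{1-\varepsilon},$$

$$\Theta_0=\frac32\cot\theta+\frac{m}{\sin\theta}-\chi\omega\,\frac{1+\varepsilon}{1-\varepsilon}\sin\theta .$$

We use $D=2\bar q\lambda$ and $\mu=\lambda^2-9/(4\varepsilon)$, so that $D^2=9+4\varepsilon\mu$. As $\varepsilon\to0$, $\mu$ stays finite and $D\to3b$. The sign is $b=+1$ for gravitational-led modes and $b=-1$ for electromagnetic-led modes [8].

*Common form –* Consider the system

$$\partial_zY=AY,\qquad A=\begin{pmatrix}\alpha&\dfrac{\beta}{z^2-1}\\ \gamma&-\alpha\end{pmatrix},\tag{3}$$

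with

$$\alpha=\eta u+\frac{(1+2iW)z+\nu}{z^2-1},\qquad \beta=\frac{D-N}{4x},\qquad \gamma=D+N,$$

$$u=\frac{1+x}{1-x},\qquad N=3+4x\Big(iW+\frac{\eta z}{1-x}\Big),\qquad D^2=9+4x\mu .$$

Both Eq. (1) and Eq. (2) take this form at $x=\varepsilon$, under the following substitutions.

| | variable | $(\eta,\nu,W)$ | $Y$ |
|---|---|---|---|
| radial | $r=1+\sigma z$ | $(i\sigma\omega,\ iP/\sigma,\ \omega)$ | $e^{-\int\alpha\,dz}\big(\tfrac{i\sigma}{2\bar q}w_\sharp,\ w\big)$ |
| angular | $z=\cos\theta$ | $(\chi\omega,\ m,\ 0)$ | $\big(\tfrac{i f_1}{2\bar q\sqrt{\sin\theta}},\ \sqrt{\sin\theta}\,f_2\big)$ |

For the radial row, use $\Delta=\sigma^2(z^2-1)$, $K=\omega\Delta+2\omega\sigma z+P$ and $R_1\pm i\lambda=i(N\pm D)/(2\bar q)$. For the angular row, use $\partial_\theta=-\sin\theta\,\partial_z$ and $\lambda\mp\Theta_1=(D\pm N)/(2\bar q)$. From now on we allow the parameters in Eq. (3) to be complex, whether or not they describe a BH.

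*Boundary conditions –* The matrix $A$ has regular singularities at $z=\pm1$. Conjugated by $\mathrm{diag}(z,1)$, it tends at infinity to a constant traceless matrix with squared eigenvalue $\eta^2u^2-4x\eta^2/(1-x)^2=\eta^2$. For $\eta\ne0$ there are thus solutions behaving as $e^{\pm\eta z}$ times a power. Up to scale, exactly one solution decays in a given sector $\mathrm{Re}(\eta z)<0$, and decay along any one ray in that sector identifies it [15].

The mode conditions of Refs. [5–7] become:

* **(H)** $(z-1)^{(1+2iW+\nu)/2}\,Y$ is holomorphic at $z=1$.
* **(O)** $Y$, continued along the real axis to large $z$ and then along a large circle to $\arg z=\pi-\arg\eta$, decays along that ray.
* **(S)** $(1\mp z)^{-|m\pm1|/2}\,Y_1$ and $(1\mp z)^{-(1+|m\pm2|)/2}\,Y_2$ are holomorphic at $z=\pm1$.

Condition (H) says that $w$ and $w_\sharp$ are regular at the horizon. Condition (O) is the usual analytic continuation of the outgoing condition. In it, $\arg\eta=\pi/2+\arg\omega$ with $-\pi/2<\arg\omega<3\pi/2$, and we follow $\arg\eta$ continuously when $\eta$ is deformed. Condition (S) is regularity on the sphere.

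The *radial problem* asks for a nonzero solution obeying (H) and (O). The *angular problem* asks for one obeying (S). A QNM is a pair $(\omega,\lambda)$ for which both are solvable.

## III. Exact formulae for the spectrum

### A. Deformation method

Write $D=3+4xp$, so that $\mu=6p+4xp^2$. Then $\beta=\beta_0+\beta_1z$ and $\gamma=\gamma_0+\gamma_1z$, with

$$\beta_0=p-iW,\quad \beta_1=-\frac{\eta}{1-x},\quad \gamma_0=6+4x(p+iW),\quad \gamma_1=\frac{4x\eta}{1-x}.\tag{4}$$

Hold $W$ and $\nu$ fixed, and let a dot denote $d/d\tau$. We define a flow by

$$\dot\eta=\eta,\qquad \dot x=-(1-x)D,\qquad \dot p=2(1-x)(p^2+W^2)-\frac{2\eta(\eta u-\nu)}{1-x}.\tag{5}$$

Since $\dot\mu=2D\dot p+4p^2\dot x$, it follows that

$$\dot\mu=\dot x\left[\frac{4\eta(\eta u-\nu)}{(1-x)^2}-4W^2\right].\tag{6}$$

**Theorem 1.** *Along any solution of Eq. (5) with $x\neq1$, solvability of the radial problem (for $\eta\neq0$) is preserved, and so is solvability of the angular problem. The function $x$ obeys the fifth Painlevé equation*

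$$\ddot x=\Big(\frac1{2x}+\frac1{x-1}\Big)\dot x^2-(x-1)^2\Big(8W^2x+\frac{9}{2x}\Big)-8\nu\eta x-8\eta^2\frac{x(x+1)}{x-1}.\tag{7}$$

*Wherever the solvable parameters of either problem form locally the graph of a holomorphic function $\mu(\eta,x)$, this function satisfies*

$$\eta\,\partial_\eta\mu=(1-x)D\left[\partial_x\mu-\frac{4\eta(\eta u-\nu)}{(1-x)^2}+4W^2\right].\tag{8}$$

*Proof. Step 1: compatibility.* Define

$$B=\begin{pmatrix}f+\eta uz&\beta_1\\ \gamma_1(z^2-1)&-f-\eta uz\end{pmatrix},\qquad f=(1-x)(p+iW).$$

We claim that

$$\dot A=\partial_zB+[B,A].\tag{9}$$

Comparing powers of $z$ in each entry, Eq. (9) is equivalent to

$$\begin{aligned}
(\eta u)^{\boldsymbol\cdot}&=\eta u+\beta_1\gamma_0-\beta_0\gamma_1,\\
\dot\beta_1&=2(f-1-2iW)\beta_1+2\eta u\beta_0,\\
\dot\beta_0&=2f\beta_0+2(\eta u-\nu)\beta_1,\\
\dot\gamma_1&=2(2+2iW-f)\gamma_1-2\eta u\gamma_0,\\
\dot\gamma_0&=-2f\gamma_0-2(\eta u-\nu)\gamma_1 .
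\end{aligned}$$

Insert Eqs. (4) and (5).

* Both sides of the first line equal $\eta u-2\eta D/(1-x)$.
* Both sides of the second equal $(1-D)\beta_1$.
* The third is the equation for $\dot p$.
* Both sides of the fourth equal $4\eta(x-D)/(1-x)$.
* The fifth reduces, after the terms in $\eta u-\nu$ cancel, to $(1-x)(p+iW)$ times the identity $-4D+8x(p-iW)=-2\gamma_0$.

This proves Eq. (9).

*Step 2: transport of solutions.* Let $U(z,\tau)$ solve $\dot U=BU$ with $U(z,\tau_0)=1$. Since $B$ is a traceless polynomial in $z$, $U$ is entire in $z$ and $\det U=1$. Given a solution $Y_0$ of Eq. (3) at $\tau_0$, set $Y=UY_0$. By Eq. (9), $V=\partial_zY-AY$ obeys $\dot V=BV$. It vanishes at $\tau_0$, hence for all $\tau$. Thus $U$ maps solutions bijectively to solutions.

*Step 3: boundary conditions.* The exponents in (H) and (S) are constant along the flow. Condition (H) is preserved because $U$ is holomorphic at $z=1$.

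In (S), the vanishing order required of $Y_2$ exceeds that of $Y_1$ by $0$ or $1$. The matrix $B$ is upper triangular at $z=\pm1$, and therefore so is $U$. Hence (S) is preserved.

For (O), note that $B$ conjugated by $\mathrm{diag}(z,1)$ is $O(|z|)$, uniformly on a compact $\tau$-path. After a step of length $h$, Gronwall's inequality gives

$$\|U\|\le C|z|\,e^{Ch|z|}\qquad(|z|\ge1).$$

On the ray $\eta(\tau_0)z<0$, the solution $Y_0$ decays as $e^{-|\eta(\tau_0)z|}$ times a power. For small $h$, $UY_0$ still decays on this ray, and the ray lies in the sector $\mathrm{Re}(\eta(\tau)z)<0$. So $UY_0$ obeys (O). The step size can be chosen uniformly because $|\eta|$ is bounded below on the path. Finitely many steps cover the path, in either direction.

*Step 4: the differential equations.* Eq. (5) gives

$$\dot D=-2(1-x)\mu+8x(1-x)W^2-\frac{8x\eta(\eta u-\nu)}{1-x}.$$

Substituting this and $\mu=(D^2-9)/(4x)$ into $\ddot x=D\dot x-(1-x)\dot D$ yields Eq. (7). Finally, the graph of $\mu(\eta,x)$ is invariant under the flow, so $\dot\mu=\eta\partial_\eta\mu+\dot x\,\partial_x\mu$. Comparison with Eq. (6) yields Eq. (8). ∎

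The theorem applies at every subextremal $(\chi,\bar q)$, with no expansion in either parameter. In the radial sector, the conserved quantities $W$ and $\nu$ amount to $M\omega$ and $(\omega-m\Omega_H)/\kappa_H$. Here $\Omega_H$ and $\kappa_H$ are the angular velocity and surface gravity of the horizon.

### B. The Kerr case

We now identify the problem at $x=0$, recovering in our variables the limit found in Ref. [8].

For $b=+1$, the coefficients (4) and the matrix $B$ are regular at $x=0$, where $\gamma=6$.

For $b=-1$, we first multiply $Y$ by $\mathrm{diag}(g,1/g)$, with $g^2=4x$. This replaces

$$\beta\to D-N,\qquad \gamma\to\frac{D+N}{4x},\qquad f\to f+\frac{\dot x}{2x}=(1-x)\Big(iW-\frac{D+3}{4x}\Big).$$

Since $(D+3)/(4x)=\mu/(D-3)$, all coefficients are regular at $x=0$, $D=-3$, where $\beta=-6$. The new $A$ and $B$ have the same shape as before, so Steps 2 and 3 hold up to and including this endpoint.

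In both cases $\beta\gamma=\mu-6iW-6\eta z$ at $x=0$. Eliminating one component gives

$$\begin{aligned}
b=+1:&\quad (z^2-1)(\partial_z-\alpha)(\partial_z+\alpha)Y_2=(\mu-6iW-6\eta z)Y_2,\\
b=-1:&\quad (\partial_z+\alpha)(z^2-1)(\partial_z-\alpha)Y_1=(\mu-6iW-6\eta z)Y_1 .
\end{aligned}\tag{10}$$

Set $s=(3+b)/2$. In the radial sector, put $Y_2=\Delta^{3/2}R$ for $s=2$ and $Y_1=\Delta^{1/2}R$ for $s=1$. Then Eq. (10) is Teukolsky's equation [16],

$$\Delta^{-s}\big(\Delta^{s+1}R'\big)'+\Big[\frac{K^2-isK\Delta'}{\Delta}+4is\omega r+s(s+1)-2-\mu\Big]R=0,\tag{11}$$

$$\Delta=(r-1)^2-\sigma^2,\qquad K=\omega\Delta+2\omega(r-1)+P .$$

We denote by $\mathcal T_s(\sigma,P,\mu)$ this equation with ingoing and outgoing conditions, regarding $\sigma$ and $P$ as independent complex parameters.

In the angular sector, put $Y_2=S\sin\theta$ for $s=2$ and $Y_1=S$ for $s=1$. Then Eq. (10) is the spin-weighted spheroidal equation with spheroidicity $\eta$. Its eigenvalues are $\mu=\Lambda_s(\eta)$, where

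$$\Lambda_s(c)={}_sA_{\ell m}(c)+c^2-2mc+s(s+1)-2,\qquad \Lambda_s(0)=(\ell-1)(\ell+2).$$

The eliminated component is recovered as $Y_1=(\partial_z+\alpha)Y_2/6$ or $Y_2=-(z^2-1)(\partial_z-\alpha)Y_1/6$. These formulae show that (H), (O) and (S) are equivalent to the standard conditions on $R$ and $S$.

The Kerr QNMs solve $\mathcal T_s(\sigma,P,\Lambda_s(\chi\omega))$ with $\sigma$ and $P$ evaluated at $\varepsilon=0$. Keeping $\varepsilon$ in $\sigma$ and $P$ gives the Dudley-Finley (DF) approximation [17], which includes the charge in the metric but ignores the mixing of the two fields.

### C. The KN case

To reach $x=0$, we use $x$ as the flow parameter and let $k\eta$ denote the running value of $\eta$. Eqs. (5) and (6) become

$$\frac{d\ln k}{dx}=-\frac1{(1-x)D},\qquad \frac{d\mu}{dx}=\frac{4(k^2\eta^2u-k\eta\nu)}{(1-x)^2}-4W^2,\qquad D^2=9+4x\mu .\tag{12}$$

We start at $x=\varepsilon$ with $k=1$ and the KN values of $\mu$ and $D$. We integrate once with the radial values of $(\eta,\nu,W)$ and once with the angular ones. The two results at $x=0$ are denoted by $(k_r,\mu_r)$ and $(k_a,\mu_a)$.

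**Theorem 2.** *Let the BH be subextremal with $\varepsilon>0$. Suppose that in both sectors*

$$4\varepsilon\max(0,-\mathrm{Re}\,\mu)+\varepsilon^2\Gamma<5,\qquad \Gamma=\frac{4(1+\varepsilon)|\eta|^2}{(1-\varepsilon)^4}+\frac{4|\eta\nu|}{(1-\varepsilon)^{5/2}}+4|W|^2 .\tag{13}$$

*Let $b=\mathrm{sign}\,\mathrm{Re}\,\lambda$ and $s=(3+b)/2$. Then both solutions of Eq. (12) exist on $[0,\varepsilon]$. The pair $(\omega,\lambda)$ is a KN QNM if and only if*

$$\mathcal T_s(k_r\sigma,\ k_rP,\ \mu_r)\ \text{ is solvable at frequency }\omega,\qquad \mu_a=\Lambda_s(k_a\chi\omega)\ \text{ for some }\ell.\tag{14}$$

*Proof.* At $x=\varepsilon$, Eq. (13) gives $\mathrm{Re}\,D^2>4$. As long as this inequality persists, we have $|D|>2$, and hence $|k|\le(1-\varepsilon)^{-1/2}$ and $|d\mu/dx|\le\Gamma$. Using $4x(\varepsilon-x)\le\varepsilon^2$, we find

$$\mathrm{Re}\,D^2\ge9-4\varepsilon\max(0,-\mathrm{Re}\,\mu(\varepsilon))-\varepsilon^2\Gamma>4 .$$

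This lower bound does not depend on $x$, so the solution stays bounded and extends to $x=0$. Moreover, $D$ never crosses the imaginary axis, so $D(0)=3b$ in both sectors.

Since $D\neq0$, the solution defines a solution of Eq. (5) along the path $\tau=\ln k(x)$. By Theorem 1 and Sec. III B, each KN problem is solvable if and only if the corresponding problem at $x=0$ is. In the radial sector, multiplying $\eta=i\sigma\omega$ by $k_r$ at fixed $\nu=iP/\sigma$ and $W=\omega$ multiplies both $\sigma$ and $P$ by $k_r$. In the angular sector, $\chi\omega$ is multiplied by $k_a$. ∎

Condition (13) holds for any fixed mode at small enough charge. It also holds, at any subextremal spin, throughout the region

$$\bar q\le\tfrac12,\qquad |\omega|\le1,\qquad |m|\le3,\qquad \mathrm{Re}\,\mu\ge-1,$$

because there $|\eta|\le1$, $|\eta\nu|\le5$ and $\Gamma<61$. The condition is only sufficient: the equivalence extends to any path along which Eq. (12) can be integrated to $x=0$.

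**Corollary 1.** *For bounded $\omega$ and $\mu$, the quantities $k_r,k_a,\mu_r,\mu_a$ are convergent power series in $\varepsilon$ near $\varepsilon=0$. With $c=\chi\omega$ and $\tilde\mu=\mu_a$,*

$$b\ln k_a=\frac\varepsilon3+\frac{9-2\tilde\mu}{54}\,\varepsilon^2+\frac{27-6\tilde\mu+2\tilde\mu^2-24c(c-m)}{243}\,\varepsilon^3+O(\varepsilon^4),\tag{15}$$

$$k_r=k_a+O(\varepsilon^5),\qquad \mu_r=\tilde\mu+\frac{2(2+3b)}{27}\,\omega^2\varepsilon^3+O(\varepsilon^4).\tag{16}$$

*Proof.* The parameters enter Eq. (12) only through $\eta^2$, $\eta\nu$ and $W^2$, which are polynomials in $\varepsilon$. After the substitution $x=\varepsilon y$, the system is holomorphic in $\varepsilon$ near zero for $y\in[0,1]$. So is its solution.

In the angular sector, $\mu(x)=\tilde\mu+4c(c-m)x+O(\varepsilon^2)$. Insert this in

$$b\ln k_a=\int_0^\varepsilon\frac{dx}{3(1-x)}\Big[1-\frac29x\mu+\frac2{27}x^2\mu^2+O(x^3)\Big].$$

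Integration gives Eq. (15).

Next let $\delta\mu(x)$ and $\delta k(x)$ be the differences between the radial and angular solutions. Both vanish at $x=\varepsilon$. By the first equation in (12), $\delta\mu=O(\varepsilon^j)$ implies $\delta k=O(\varepsilon^{j+2})$, and this applies at once with $j=1$. The coefficients of the two sectors differ by

$$\eta_r^2-\eta_a^2=-(1-\varepsilon)\omega^2,\qquad \eta_r\nu_r-\eta_a\nu_a=-(2-\varepsilon)\omega^2 .$$

Therefore

$$\frac{d\,\delta\mu}{dx}=\frac{4\omega^2E}{(1-x)^2}+O(\varepsilon^3),\qquad E=(2-\varepsilon)k-(1-\varepsilon)uk^2-(1-x)^2 .$$

Write $k=1+\kappa$, where $\kappa=b(\varepsilon-x)/3+O(\varepsilon^2)$. The terms of order zero and one in $E$ cancel, leaving

$$E=2\varepsilon x-3x^2+(\varepsilon-4x)\kappa-\kappa^2+O(\varepsilon^3).$$

Hence $\delta\mu=O(\varepsilon^3)$ and $\delta k=O(\varepsilon^5)$. Finally, $\int_0^\varepsilon E\,dx=-(b/18+1/27)\varepsilon^3+O(\varepsilon^4)$, which gives Eq. (16). ∎

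## IV. Implications for GW data

### A. Previous constraints on BH charges

The bounds of Refs. [2,3] use numerical KN frequencies, while Ref. [18] used an ansatz based on null geodesics. Ref. [19] compared test-field frequency shifts with the KN ones and found them to be similar. The analyses [2,3] require external information on the remnant to obtain a useful bound, because of the correlation with the spin. The reduction lets us isolate the part of this correlation that is caused by mixing.

### B. Methods

*Template –* Near a Kerr QNM, the radial and angular conditions are the zeros of two holomorphic functions, such as Leaver's continued fractions [20]. We call the mode *simple* if their Jacobian with respect to $(\omega,\mu)$ is nonzero.

For a simple mode, the implicit function theorem and Corollary 1 show that the KN frequency is analytic in $\varepsilon$. Up to an error $O(\bar q^8)$, it is the root of

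$$\mathcal T_s\Big(k\sigma,\ kP,\ \tilde\mu+\tfrac{2}{27}(2+3b)\,\omega^2\varepsilon^3\Big),\qquad \tilde\mu=\Lambda_s(k\chi\omega),\tag{17}$$

with $k$ given by Eq. (15). This one prescription covers all multipoles and overtones of both branches, with no expansion in the spin. It needs only a Teukolsky solver that accepts complex $\sigma$ and $P$. Integrating Eq. (12) in place of using the series removes the truncation error.

*One-third law –* Let $\Omega_{\rm KN}(\chi,\varepsilon)$ and $\Omega_{\rm DF}(\chi,\varepsilon)$ be the values of $M\omega$ that continue a given simple Kerr mode $\Omega(\chi)$.

**Corollary 2.** *For every simple mode and every subextremal spin,*

$$\Omega_{\rm KN}(\chi,\varepsilon)=\Omega_{\rm DF}\Big(\chi\big(1+\tfrac b3\varepsilon\big),\ \big(1-\tfrac{2b}3\big)\varepsilon\Big)+O(\varepsilon^2).\tag{18}$$

*In particular, at $\varepsilon=0$,*

$$\partial_\varepsilon\Omega_{\rm KN}=\begin{cases}\tfrac13\,\partial_\varepsilon\Omega_{\rm DF}+\tfrac13\,\chi\,\partial_\chi\Omega,&\text{gravitational-led},\\[3pt] \tfrac53\,\partial_\varepsilon\Omega_{\rm DF}-\tfrac13\,\chi\,\partial_\chi\Omega,&\text{electromagnetic-led}.\end{cases}\tag{19}$$

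*Proof.* Put $\tilde\chi=(1+b\varepsilon/3)\chi$ and $\tilde\varepsilon=(1-2b/3)\varepsilon$. With $k=1+b\varepsilon/3+O(\varepsilon^2)$, the following hold up to $O(\varepsilon^2)$:

$$k^2\sigma^2=1-\tilde\chi^2-\tilde\varepsilon,\qquad kP=(2-\tilde\varepsilon)\omega-\tilde\chi m,\qquad k\chi\omega=\tilde\chi\omega .$$

Thus Eq. (17) differs by $O(\varepsilon^2)$ from the DF problem with parameters $(\tilde\chi,\tilde\varepsilon)$. Since the mode is simple, the roots also differ by $O(\varepsilon^2)$. ∎

To leading order, a gravitational ringdown is therefore that of a test field on a BH of the same mass, with charge $\bar q/\sqrt3$ and spin $\chi(1+\bar q^2/3)$. The same two replacements apply to all modes at once.

### C. An estimate for GW250114

This subsection is an approximate recasting of published intervals. It is not an analysis of strain data, and none of the theorems depends on it.

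We follow the logic of the null test of Ref. [2], taking the remnant mass and spin from the full signal. For GW250114, the LIGO-Virgo-KAGRA Collaboration reports, at 90% credibility [21], a late-time ringdown frequency $f_{220}=247\pm6$ Hz. The full-signal values are $(1+z)M_f=68.1^{+0.8}_{-0.9}\,M_\odot$ and $\chi_f=0.68\pm0.01$.

At $\chi=0.68$, the fit of Ref. [2] gives $\mathrm{Re}\,\Omega=0.5239$ for $\bar q=0$ and $0.5355$ for $\bar q=0.25$, with $\partial_\chi\ln\mathrm{Re}\,\Omega\simeq0.79$. The Kerr prediction is then $248.6$ Hz, and charge raises it by a fraction of about $0.35\,\bar q^2$. By Eq. (19), about half of this coefficient, $0.68\times0.79/3\simeq0.18$, is the rescaling of the spin.

We treat the three intervals as independent Gaussians. They contribute fractional standard deviations of 1.47%, 0.76% and 0.48% to the frequency comparison, or 1.73% in total. The measured offset is negative, which can only tighten an upper limit, so we set it to zero. For a prior uniform in $\bar q$, the posterior is then proportional to $e^{-I\bar q^4/2}$, with $I=(0.35/0.0173)^2$. Its 90th percentile is

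$$\bar q_{90}=1.11\,I^{-1/4}\simeq0.25 .\tag{20}$$

The improvement over $0.33$ comes from the louder event. As in Ref. [2], the remnant parameters assume the Kerr hypothesis and use overlapping data. Eq. (20) is therefore a null test and should not be read as a measurement of the charge.

## V. Future measurement prospects

A measurement from the ringdown alone must leave the mass and spin free. Consider a template

$$h=\sum_jC_j\,e^{-i\Omega_j(\chi,\varepsilon)\,t/M}$$

made of finitely many simple gravitational-led modes, possibly with their mirror modes, each with a free complex amplitude $C_j$. The template of Ref. [2] is of this form, since its angular factors can be absorbed in the $C_j$. The detector response may be any real-linear map, and the noise is Gaussian with any fixed covariance.

**Theorem 3.** *Let $I_{\rm KN}$ and $I_{\rm DF}$ be the Fisher information on $\varepsilon$ at $\varepsilon=0$, after marginalising over $M$, $\chi$ and the amplitudes, computed with KN and DF frequencies respectively. For every spin, set of modes, choice of amplitudes and detector network,*

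$$I_{\rm KN}=\tfrac19\,I_{\rm DF}.\tag{21}$$

*Proof.* At $\varepsilon=0$ the two templates coincide, and so do their derivatives with respect to $M$, $\chi$ and the amplitudes. Let $\Pi$ project orthogonally off the real span of these derivatives, in the noise-weighted inner product. The marginalised information is $\|\Pi\,\partial_\varepsilon h\|^2$.

The coefficients in Eq. (19) are real and the same for every mode. The chain rule then gives

$$\partial_\varepsilon h_{\rm KN}=\tfrac13\,\partial_\varepsilon h_{\rm DF}+\tfrac13\,\chi\,\partial_\chi h .$$

Since $\Pi\,\partial_\chi h=0$, we obtain $\Pi\,\partial_\varepsilon h_{\rm KN}=\tfrac13\Pi\,\partial_\varepsilon h_{\rm DF}$. ∎

Suppose that $I_{\rm DF}>0$ and that the signal-to-noise ratio (SNR) is high enough for the linear-signal approximation to hold. For a neutral source with noise $n$, the marginal likelihood is then proportional to $\exp(-\frac12\|\Pi n-\varepsilon\,\Pi\,\partial_\varepsilon h\|^2)$. The KN likelihood is the DF one with $\varepsilon$ replaced by $\varepsilon/3$.

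With a prior uniform in $\bar q$, every upper limit is thus $\sqrt3$ times larger than the DF prediction, for each noise realisation. Reaching a given limit takes three times the SNR. Adding overtones or higher multipoles can increase $I_{\rm KN}$, but cannot change this ratio. Similar frequency shifts in the two descriptions therefore do not imply similar sensitivity to the charge.

## VI. Conclusions

We showed that the charge dependence of the separated KN problem is an isomonodromic flow, with $Q^2/M^2$ as the Painlevé V variable. In the domain (13), the flow reduces the coupled problem exactly to Teukolsky's equations. It replaces mode-by-mode fits with a single prescription, given here explicitly through $O(\bar q^6)$. It also shows that mixing removes exactly two thirds of the leading charge signature that can be told apart from changes in mass and spin.

We have not proved that the flow reaches zero charge for every mode of every subextremal BH, although Theorem 1 holds throughout that range. Theorem 3 concerns templates made of gravitational-led modes only. The electromagnetic-led modes have the opposite spin rescaling in Eq. (19), so detecting one would supply information of a different kind. The estimate $\bar q\lesssim0.25$ remains to be confirmed by a full analysis of the GW250114 data.

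## Appendix: Analytical checks

*Angular eigenvalue –* Let $L=\ell(\ell+1)$ and $D_0^2=9+4x(L-2)$. The first-order result of Ref. [7], which is exact in the charge, reads in our variables

$$\mu=L-2+\mu^{(1)}\eta+O(\eta^2),\qquad \mu^{(1)}=-\frac mL\,\frac{2(1+x)(L-2)+D_0+9}{1-x}.$$

At order $\eta$, Eq. (8) requires

$$\partial_x\mu^{(1)}-\frac{\mu^{(1)}}{(1-x)D_0}=-\frac{4m}{(1-x)^2}.$$

This holds identically in $x$, as follows from $\partial_xD_0=2(L-2)/D_0$.

*Algebraically special frequencies –* These are fixed by monodromy data, so the reduction must reproduce them. For Eq. (11) with $s=2$, they are the zeros of the Starobinsky constant [13,22],

$$\mathcal C^2=\mu^2(\mu+2)^2+144\omega^2+96\mu X+8\mu(5\mu+6)Z+144Z^2,$$

where $X=(1-\sigma^2)\omega^2$ and $Z=(2\omega-P)\omega-X$. At $\chi=0$, the replacement $(\sigma,P)\to(k\sigma,kP)$ with Eq. (15) gives, through $O(\varepsilon^3)$,

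$$\frac X{\omega^2}=\frac\varepsilon3+\frac{3+2\mu}{27}\varepsilon^2+\frac{15+6\mu-4\mu^2}{243}\varepsilon^3,\qquad \frac Z{\omega^2}=-\frac29\varepsilon^2+\frac{\mu-15}{81}\varepsilon^3 .$$

Including the shift $\mu\to\mu+\frac{10}{27}\omega^2\varepsilon^3$ of Eq. (16), we find

$$\mathcal C^2=\mu^2(\mu+2)^2+\omega^2\Big[144+32\mu\varepsilon-\frac{16}9\mu^2\varepsilon^2+\frac{32}{81}\mu^3\varepsilon^3\Big]+O(\varepsilon^4).$$

The bracket is the expansion of $4\big(3+\sqrt{9+4\varepsilon\mu}\big)^2$. The zeros therefore agree through $O(\bar q^6)$ with the exact Reissner-Nordström values $\omega=\pm i\mu(\mu+2)/[2(3+D)]$ [22].

*Large multipoles –* The odd-parity Reissner-Nordström potentials are $V=\Delta r^{-5}[Lr-3-D+4\varepsilon/r]$ [13]. Expand first in $\varepsilon$ and then take $L$ large. At the peak $r=3$, the fractional change of $V$ is $\varepsilon/3-2b\varepsilon/9$, against $\varepsilon/3$ for a test field. The ratio is $1-2b/3$, in agreement with Eq. (18).
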